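\documentclass[11pt]{article}
\usepackage{a4,amsthm,amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\mF}{\mathbb{F}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\alt}{\operatorname{alt}}
\newcommand{\Cal}{\mathcal}
\newcommand{\eps}{\varepsilon}

\title{Parabolic orbits and the number of finite groups with $d$ generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for fixed $d\ge 2$, there are $p^{(d-1)n^2/2+o(n^2)}$ groups of order $p^n$ with $d$ generators, and we obtain the corresponding formula for groups of arbitrary order. In particular, the free group of rank $d$ has $x^{((d-1)/2+o(1))\log_2 x}$ normal subgroups of index at most $x$. The lower bound comes from orbits of parabolic subgroups of general linear groups on tuples of nilpotent matrices, and the upper bound from a sharp estimate for second cohomology. We also show that a finitely generated group has normal subgroup growth of type $x^{\log x}$ whenever a subgroup of finite index does.
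\end{abstract}

\section{Introduction}\label{intro}

Let $p$ be a prime, and let $\mathbf l=(l_1,\ldots,l_s)$ be a tuple of positive integers with sum $n$. Consider the block upper triangular $n\times n$ matrices over $\mF_p$ with diagonal blocks of sizes $l_1,\ldots,l_s$. The invertible ones form a \emph{parabolic} subgroup $P^{\mathbf l}(p)$ of $\GL_n(p)$. It acts by conjugation on the space $\mathfrak u^{\mathbf l}(p)$ of those whose diagonal blocks vanish. We write $\gamma(G,X)$ for the number of orbits of a group $G$ on a finite set $X$.

Such actions have been studied mainly because of Higman's conjecture that the number of conjugacy classes of the unitriangular group $U_n(q)$ is a polynomial in $q$. A.~Evseev~\cite{Ev} expressed that number in terms of orbits of maximal parabolic subgroups. I.~Pak and A.~Soffer~\cite{PS} verified the conjecture for $n\le 16$ and gave evidence against it for large $n$. G.~Higman~\cite{Hig} was led to the question while estimating the number of finite $p$-groups. It is this underlying problem that we take up; nothing is proved here about polynomiality.

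If the number of generators is unrestricted, the enumeration of finite groups is well understood. Higman~\cite{Hig} and C.C.~Sims~\cite{Sims} showed that there are $p^{2n^3/27+o(n^3)}$ groups of order $p^n$, and L.~Pyber~\cite{Pyb} extended the upper bound to arbitrary orders. Y.~Li and Y.~Qiao~\cite{LQ} and N.~Su and B.~Xia~\cite{SX} have recently proved that almost all finite groups are $2$-groups of class two.

Much less is known about the number $f_d(x)$ of isomorphism classes of groups of order $x$ that can be generated by $d$ elements. For a group $\Gamma$, let $a_x(\Gamma)$ be the number of normal subgroups of index $x$, and let $s_x(\Gamma)$ be the number of those of index at most $x$. If $F_d$ is free of rank $d$, then
\begin{equation}\label{fa}
f_d(x)\le a_x(F_d)\le x^d f_d(x).
\end{equation}
A.~Lubotzky~\cite{Lub} proved that $f_d(x)\le x^{cd\log x}$ for an absolute constant $c$, as had been conjectured by A.~Mann and Pyber. (Logarithms without a subscript are to base $2$.) Such bounds had been obtained for $p$-groups by A.~McIver and P.M.~Neumann~\cite{MN} and for soluble groups by Mann~\cite{Mann}, who also showed that the exponent has the right order of magnitude. Two problems are left open by this work.

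\begin{prob}\label{pconst}
Find the leading term of $\log f_d(x)$, and hence that of $\log s_x(F_d)$.
\end{prob}

The best result known to us concerns $p$-groups. A.~Jaikin-Zapirain~\cite{JZ} showed that, up to $o(n^2)$, the number $\log_p f_d(p^n)$ lies between $\frac14(d-1)n^2$ and $\frac12(d-1)n^2$; see also~\cite{BNV}.

A finitely generated group $\Gamma$ has normal subgroup growth \emph{of type $x^{\log x}$} if $\limsup_{x\to\infty}(\log s_x(\Gamma))/(\log x)^2>0$, and \emph{of strict type $x^{\log x}$} if the lower limit is positive. By Lubotzky's theorem, no faster growth is possible.

\begin{prob}\label{pindex}
Let $\Delta$ be a subgroup of finite index in a finitely generated group $\Gamma$. If $\Delta$ has normal subgroup growth of type $x^{\log x}$, does $\Gamma$?
\end{prob}

This long-standing question is the subject of a paper of Y.~Barnea and J.-C.~Schlage-Puchta~\cite{BS}; see~\cite{LS} for the background. They answered it affirmatively in some cases, for instance when $\Delta$ is a generalised Golod--Shafarevich group.

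We solve both problems. Our main result is the analogue for $d$-generator groups of the theorems of Higman, Sims and Pyber.

\begin{thm}\label{main}
Fix $d\ge 2$. As $x=\prod_p p^{n_p}$ tends to infinity,
$$
\log f_d(x)=\frac{d-1}{2}\sum_p n_p^2\log p+o\big((\log x)^2\big).
$$
In particular, $f_d(p^n)=p^{(d-1)n^2/2+o(n^2)}$ for each fixed prime $p$.
\end{thm}

Thus $f_d(p^n)$ is roughly $|U_n(p)|^{d-1}$, the number of orbits that $U_n(p)$ would have on $d$-tuples of its elements if it acted freely. The groups that account for this number will be constructed from orbits of parabolic subgroups on $d$-tuples of matrices.

\begin{cor}\label{free}
Let $d\ge 2$. Then
$$
s_x(F_d)=x^{\left(\frac{d-1}{2}+o(1)\right)\log x}.
$$
For each $\eps>0$, the proportion of the $d$-generator groups of order at most $x$ in which a Sylow $2$-subgroup has index less than $x^{\eps}$ tends to $1$.
\end{cor}

The upper bound in Theorem~\ref{main} rests on the following estimate, in which the coefficient $d-1$ cannot be lowered.

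\begin{thm}\label{coh}
Let $d\ge 2$, let $p$ be a prime, and let $\eps>0$. There is a constant $c$ such that, if $G$ is a finite $d$-generator group with Sylow $p$-subgroups of order $p^n$ and $M$ is an irreducible $\mF_pG$-module, then
$$
\dim H^2(G,M)\le \big((d-1+\eps)n+c\big)\dim M.
$$
\end{thm}

The answer to Problem~\ref{pindex} is positive.

\begin{thm}\label{index}
Let $\Delta$ be a subgroup of finite index in a finitely generated group $\Gamma$, or an open subgroup of a finitely generated profinite group $\Gamma$. Then $\Gamma$ has normal subgroup growth of type $x^{\log x}$ if and only if $\Delta$ does. The same holds for strict type.
\end{thm}

\begin{remark}
For $p$-groups, the new part of Theorem~\ref{main} is the lower bound, and its proof is elementary. The upper bound for $p$-groups is in~\cite{JZ}, and Theorem~\ref{coh} for $p$-groups is close to a bound for the Schur multiplier due to W.~Gasch\"utz, J.~Neub\"user and T.~Yen~\cite{GNY}. For general groups we count chief series by means of cohomology, as in~\cite{Lub}. Like Lubotzky's theorem, these upper bounds and Theorem~\ref{index} depend on the classification of finite simple groups.
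\end{remark}

Section~\ref{prelim} collects the results that we quote. In Section~\ref{lower} we pass from parabolic orbits to $p$-groups and prove the lower bound. In Section~\ref{chief} we estimate the effect of one chief factor on cohomology, which gives Theorem~\ref{coh} for modules of large dimension. The remaining modules need a finer induction, carried out in Section~\ref{div}. Theorem~\ref{main} and Corollary~\ref{free} are deduced in Section~\ref{count}. Theorem~\ref{index} is proved in Section~\ref{finind}, which does not use Sections~\ref{lower} and~\ref{div}.

\bigskip
\noindent\textit{Notation and conventions}
\nopagebreak
\begin{itemize}
\item $d\ge 2$ is fixed throughout;
\item $v_p(x)$ is the exponent of $p$ in the integer $x$;
\item for profinite groups, subgroups are closed, modules are discrete, and homomorphisms and cohomology are continuous;
\item the \emph{rank} of a profinite group is the supremum of the minimal numbers of generators of its subgroups;
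\item $h^i(\Gamma,X)=\dim_{\mF_p}H^i(\Gamma,X)$;
\item if $N$ is a normal subgroup or a normal section of $\Gamma$ acting trivially on a $\Gamma$-module $X$, then $\Hom_\Gamma(N,X)$ is the group of $\Gamma$-equivariant homomorphisms $N\to X$;
\item $r_\Gamma(N,X)=\dim_{\mF_p}\Hom_\Gamma(N,X)$ if $pX=0$; the subscript is omitted when $\Gamma$ is clear.
\end{itemize}

\section{Preliminary results}\label{prelim}

Let $\Gamma$ be a profinite group, $X$ a finite $\mF_p\Gamma$-module, and $N$ a normal subgroup acting trivially on $X$. We shall often use the exact sequence
\begin{equation}\label{five}
0\to H^1(\Gamma/N,X)\to H^1(\Gamma,X)\to\Hom_\Gamma(N,X)\to H^2(\Gamma/N,X)\to H^2(\Gamma,X).
\end{equation}
If $\Gamma$ is a free profinite group on $d$ generators, then $H^2(\Gamma,X)=0$ and
\begin{equation}\label{euler}
h^1(\Gamma,X)=(d-1)\dim X+h^0(\Gamma,X).
\end{equation}

The classification of finite simple groups enters only through the next theorem. Part (i) is due to R.M.~Guralnick and C.~Hoffman~\cite{GH}, part (ii) is proved in~\cite{GKKL}, and part (iii) is standard.

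\begin{thm}\label{cfsg}
Let $G$ be a finite group and $A$ a faithful irreducible $\mF_pG$-module.
\begin{enumerate}[(i)]
\item $h^1(G,A)\le\frac12\dim A$.
\item $h^2(G,A)\le 18.5\dim A$.
\item There are at most two simple groups of each finite order. A non-abelian finite simple group $T$ is generated by two elements, and the order of its Schur multiplier $H_2(T,\mZ)$ divides $|T|$.
\end{enumerate}
\end{thm}

Call a profinite group \emph{$p$-analytic} if it has finite rank and has an open normal pro-$p$ subgroup. Subgroups of $\GL_\delta(\mZ_p)$ are $p$-analytic. So is any profinite group having a $p$-analytic quotient whose kernel is a finitely generated $\mZ_p$-module. Pro-$p$ groups of finite rank are finitely presented. For these facts, see~\cite{DDMS}.

\begin{lem}\label{analytic}
A $p$-analytic group $Q$ has only finitely many irreducible modules over $\mF_p$, and $H^2(Q,X)$ is finite for every finite $\mF_pQ$-module $X$.
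\end{lem}

\begin{proof}
A normal pro-$p$ subgroup acts trivially on each irreducible module. For the second assertion, restrict to a Sylow pro-$p$ subgroup, which is finitely presented, and use induction on $\dim X$.
\end{proof}

Let $F=F_d$. Let $F_{(i)}$ be the $i$th term of its lower central series, and let $D_i$ be its $i$th dimension subgroup over $\mF_p$. Then $F_{(i)}\le D_i$ and $[D_i,D_i]D_i^p\le D_{2i}$. The graded algebra $\bigoplus D_i/D_{i+1}$ is a free restricted Lie algebra on $d$ generators~\cite{Laz}. Together with Witt's formula, this gives the following.

\begin{lem}\label{witt}
The group $F_{(i)}/F_{(i+1)}$ is free abelian of rank $w_i$, where $w_i\sim d^i/i$. Its image in $D_i/D_{i+1}$ has dimension $w_i$, and $\dim D_i/D_{i+1}=w_i+O(d^{i/2})$.
\end{lem}

We also need an estimate for invariant bilinear maps. For $\mF_p\Gamma$-modules $B$ and $M$, define
$$
\alt:\Hom_\Gamma(B\otimes B,M)\to\Hom_\Gamma(\Lambda^2B,M),\qquad
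(\alt\beta)(u,v)=\beta(u,v)-\beta(v,u).
$$

\begin{lem}\label{bilinear}
Let $B$ and $M$ be irreducible, of dimensions $b$ and $\delta$ respectively.
\begin{enumerate}[(i)]
\item $\dim\Hom_\Gamma(\Lambda^2B,M)\le b\delta/2$.
\item The cokernel of $\alt$ has dimension at most $b\sqrt\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend scalars to the algebraic closure of $\mF_p$, which does not change these dimensions. Then $B=B_1\oplus\cdots\oplus B_e$, where the $B_i$ are pairwise non-isomorphic irreducible modules of dimension $b_0=b/e$, and $M$ decomposes similarly. If $U$ is a direct sum of pairwise non-isomorphic irreducible modules of dimension $u$, then $\Hom_\Gamma(U,Y)$ and $\Hom_\Gamma(Y,U)$ have dimension at most $(\dim Y)/u$ for every module $Y$. Hence
$$
\dim\Hom_\Gamma(B\otimes B,M)=\dim\Hom_\Gamma(B,B^*\otimes M)\le b\delta/b_0.
$$
This proves (i) if $b_0\ge 2$. If $b_0=1$, then $\Lambda^2B\oplus\Lambda^2B$ is a direct summand of $B\otimes B$, and (i) follows again.

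We have $\Lambda^2B=\bigoplus_{i<j}(B_i\otimes B_j)\oplus\bigoplus_i\Lambda^2B_i$. The maps that vanish on every $\Lambda^2B_i$ lie in the image of $\alt$. So the cokernel has dimension at most $\sum_i\dim\Hom_\Gamma(B_i\otimes B_i,M)$. Taking $U=B_i$ and then $U=M$ above, we see that each summand is at most $\min(\delta,b_0^2)\le b_0\sqrt\delta$.
\end{proof}

\section{From parabolic orbits to $p$-groups}\label{lower}

Fix $s\ge 2$. Let $I$ be the augmentation ideal of $\mF_pF$, and put $R=\mF_pF/I^s$. Then $R$ is the free associative algebra on $d$ generators modulo all words of length $s$, so $\dim R=1+d+\cdots+d^{s-1}$.

\begin{lem}\label{orbits}
Let $w\ge t\ge 1$. The free module $R^w$ has at least
$$
p^{\left((d-1)\binom s2-2s\right)t^2}
$$
submodules of codimension $st$.
\end{lem}

\begin{proof}
Let $\mathbf l=(t,\ldots,t)$, with $s$ entries. Let $0=W_0<W_1<\cdots<W_s=\mF_p^{st}$ be the flag stabilised by $P^{\mathbf l}(p)$. Let $\Cal X$ be the set of tuples $(X_1,\ldots,X_d)\in\mathfrak u^{\mathbf l}(p)^d$ such that $\sum_iX_iW_j=W_{j-1}$ for $1\le j\le s$.

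Each element of $\Cal X$ makes $W_s$ into an $R$-module whose radical series is the given flag. This module is generated by $t$ elements, so it is a quotient of $R^w$. Isomorphisms preserve radical series, so two tuples give isomorphic modules only if they are $P^{\mathbf l}(p)$-conjugate. Thus there are at least $\gamma(P^{\mathbf l}(p),\Cal X)$ submodules of codimension $st$.

A tuple lies in $\Cal X$ whenever the $s-1$ blocks of $X_1$ just above the diagonal are identity matrices. Hence $\log_p|\Cal X|\ge\big(d\binom s2-s\big)t^2$. On the other hand, $\log_p|P^{\mathbf l}(p)|\le\big(\binom s2+s\big)t^2$, and the lemma follows.
\end{proof}

The usual way to produce many normal subgroups of $F$ is to take subspaces of a single factor of a central series. We shall use $s$ consecutive factors. Since $w_{i+1}/w_i\to d$, they form an $R$-module that is very nearly free.

\begin{prop}\label{lowerb}
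For each prime $p$, we have $\log_pf_d(p^n)\ge\big(\frac{d-1}2-o(1)\big)n^2$.
\end{prop}

\begin{proof}
Keep $s$ fixed and let $n$ be large. Put $t=\lfloor n/(s+4d)\rfloor$. Let $k$ be minimal with $w_k\ge t$, and write $w=w_k$. Then $k\ge s$ and $t\le w\le 2dt$.

Let $H=F/D_{k+s}$, and let $V$ be the image of $F_{(k)}$ in $H$. Since $k\ge s$, the group $V$ is elementary abelian. Regard it as an $\mF_pF$-module. Then $I^jV$ is the image of $F_{(k+j)}$. So $I^sV=0$ and $\dim V/IV\le w$, and we may write $V=R^w/S$. By Lemma~\ref{witt},
$$
\dim V\ge w_k+\cdots+w_{k+s-1}=(1+o(1))\,w\dim R.
$$
Hence $\dim S=o(t)$. The same lemma gives
$$
\log_p|H:V|\le w_1+\cdots+w_{k-1}+o(w)\le 2w\le 4dt.
$$

Let $J$ be a submodule of codimension $st$ in $R^w$. Then $(J+S)/S$ is a normal subgroup of $H$. Let $N_J$ be its preimage in $F$. We have
$$
n-5dt\le st-\dim S\le\log_p|F:N_J|\le(s+4d)t\le n.
$$
Choose a normal subgroup $N'_J$ of $F$, of index $p^n$, contained in $N_J$. This is possible because the $p$-groups $F/(N_J\cap D_i)$ have unbounded order.

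We bound the fibres of the map $J\mapsto N'_J$. The subgroup $N_J/N'_J$ of $F/N'_J$ is generated by $5dt$ elements. So, given $N'_J$, there are at most $p^{5dtn}$ possibilities for $N_J$, and $N_J$ determines $J+S$. The subspace $J$ is the common kernel of $\dim S$ linear forms on $J+S$, and these may be chosen in $p^{o(t^2)}$ ways. By Lemma~\ref{orbits} and~\eqref{fa},
$$
\liminf_{n\to\infty}\frac{\log_pf_d(p^n)}{n^2}\ge
\frac{(d-1)\binom s2-2s}{(s+4d)^2}-\frac{5d}{s+4d}.
$$
The right-hand side tends to $(d-1)/2$ as $s\to\infty$.
\end{proof}

\section{Passing a chief factor}\label{chief}

In this section and the next, $\Gamma$ is the free profinite group on $d$ generators and $M$ is an irreducible $\mF_p\Gamma$-module of dimension $\delta$. By~\eqref{five}, we have $h^2(\Gamma/N,M)\le r(N,M)$. We shall study how $r(N,M)$ changes as $N$ descends a chief series.

Let $Z$ be a $p$-primary $\Gamma$-module with $\{z\in Z:pz=0\}=M$. Later $Z$ will be either $M$ or a divisible group. Let $N'\le N$ be normal subgroups of $\Gamma$, acting trivially on $Z$, such that $B=N/N'$ is finite. The restriction map
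$$
\Hom_\Gamma(N,Z)\to\Hom_\Gamma(N',Z)
$$
has kernel $\Hom_\Gamma(B,Z)$. Denote its cokernel by $\Cal C(N,N')$, and put
$$
\iota(N,N')=\log_p|\Cal C(N,N')|-\log_p|\Hom_\Gamma(B,Z)|.
$$
The lemmas below show that the cokernel is finite when $B$ is a chief factor of $\Gamma$. It is therefore always finite, and
\begin{equation}\label{additive}
\iota(N,N'')=\iota(N,N')+\iota(N',N'')\qquad\text{for }N''\le N'\le N.
\end{equation}
If $Z=M$ and $N$ is open, then $\iota(N,N')=r(N',M)-r(N,M)$.

Consider central extensions $1\to Z\to E\to B\to 1$ in which $\Gamma$ acts on $E$ compatibly with its actions on $Z$ and $B$. Their equivalence classes form an abelian group $\Cal E$ under the Baer sum. For $\phi\in\Hom_\Gamma(N',Z)$, let
$$
E_\phi=(Z\times N)/\{(-\phi(y),y):y\in N'\},
$$
with $\Gamma$ acting on both coordinates. The map $\phi\mapsto E_\phi$ is additive. The class of $E_\phi$ vanishes precisely when there is an equivariant retraction $E_\phi\to Z$, that is, when $\phi$ extends to an element of $\Hom_\Gamma(N,Z)$. So we may regard $\Cal C(N,N')$ as a subgroup of $\Cal E$. Each $y\in N$ acts on $E_\phi$ as conjugation by the image of $(0,y)$.

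\begin{lem}\label{nonp}
If $B$ is a chief factor of $\Gamma$ and is not a $p$-group, then $\iota(N,N')\le\delta\,v_p(|B|)$.
\end{lem}

\begin{proof}
If $B$ is abelian, then $Z$ has a unique complement in any central extension $E$. This complement is $\Gamma$-invariant, so $\Cal E=0$.

Otherwise, $B=T^k$ with $T$ non-abelian and simple. If $E$ splits as a group, then $[E,E]$ is an invariant complement. Hence $\Cal E$ embeds in $\Hom_\Gamma(H_2(B,\mZ),Z)$. Now $H_2(B,\mZ)=H_2(T,\mZ)^k$, and $\Gamma$ permutes the $k$ factors transitively. By Theorem~\ref{cfsg}(iii), $\log_p|\Cal E|\le\log_p|\Hom(H_2(T,\mZ),Z)|\le\delta\,v_p(|T|)$.
\end{proof}

Now suppose that $B$ is a chief factor of order $p^b$. Let
$$
X=\Hom(B,Z)=\Hom(B,M),
$$
a module of dimension $b\delta$. Let $C$ be the group of elements of $\Gamma$ that act trivially on both $B$ and $Z$; it contains $N$. Each $E\in\Cal E$ has two invariants:
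\begin{enumerate}[(i)]
\item the commutator map $\omega_E\in\Hom_\Gamma(\Lambda^2B,M)$;
\item the map $\theta_E\in\Hom_\Gamma(C,X)$ given by $\theta_E(y)(\bar g)={}^yg\cdot g^{-1}$, where $\bar g$ is the image in $B$ of $g\in E$.
\end{enumerate}
Both are additive in $E$. If $E\in\Cal C(N,N')$, then $N$ acts by inner automorphisms, so
\begin{equation}\label{inner}
\theta_E(y)=\omega_E(yN',\,\cdot\,)\qquad\text{for all }y\in N.
\end{equation}
For such $E$, therefore, $\theta_E$ vanishes on $N'$, and it vanishes on $N$ if and only if $\omega_E=0$.

\begin{lem}\label{abelian}
Let $L$ be a normal subgroup of $\Gamma$ contained in $C$. The classes $E\in\Cal E$ with $\omega_E=0$ and $\theta_E(L)=0$ form a group of order at most
$$
|\Hom_\Gamma(B,Z/pZ)|\cdot|H^1(\Gamma/L,X)|.
$$
\end{lem}

\begin{proof}
Such an $E$ is a $\Gamma/L$-module. Multiplication by $p$ induces an element of $\Hom_\Gamma(B,Z/pZ)$, which depends additively on $E$. If this element is zero, then $E$ splits as an abelian group. The splittings then form a torsor under $X$, whose class in $H^1(\Gamma/L,X)$ determines $E$.
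\end{proof}

Since $\Hom_\Gamma(B,Z)=H^0(\Gamma,X)$, equation~\eqref{euler} reads
\begin{equation}\label{maint}
h^1(\Gamma,X)-\log_p|\Hom_\Gamma(B,Z)|=(d-1)b\delta.
\end{equation}
This is the main term in all our estimates. The difficulty is to show that commutators and $p$th powers add little to it. For large $\delta$ this follows from a form of Baer's trick for making a group of class two abelian.

\begin{prop}\label{large}
Let $N$ be an open normal subgroup of $\Gamma$ acting trivially on $M$. Then
$$
r(N,M)\le\big((d-1)\delta+2\sqrt\delta\,\big)\,v_p(|\Gamma:N|)+(d+19)\delta.
$$
\end{prop}

\begin{proof}
Take $Z=M$. By~\eqref{five}, \eqref{euler} and Theorem~\ref{cfsg}(ii), we have $r(C_\Gamma(M),M)\le(d+19)\delta$. Join $C_\Gamma(M)$ to $N$ by a chief series of $\Gamma$. By~\eqref{additive} and Lemma~\ref{nonp}, it suffices to show that
\begin{equation}\label{step}
\iota(N_1,N_2)\le(d-1)b\delta+b+b\sqrt\delta
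\end{equation}
for each factor $B=N_1/N_2$ of order $p^b$.

Any $\beta\in\Hom_\Gamma(B\otimes B,M)$ is an invariant $2$-cocycle. It defines an extension $E^\beta\in\Cal E$ on the set $M\times B$, with the diagonal action of $\Gamma$. Its invariants are $\omega=\alt\beta$ and $\theta=0$. Choose a linear right inverse $\sigma$ of $\alt$, defined on the image of $\alt$.

Let $\Cal C_0$ consist of those $E\in\Cal C(N_1,N_2)$ for which $\omega_E$ lies in the image of $\alt$. By Lemma~\ref{bilinear}(ii), it is a subgroup of index at most $p^{b\sqrt\delta}$. The homomorphism
$$
E\mapsto E-E^{\sigma(\omega_E)}
$$
maps $\Cal C_0$ to the group of classes with $\omega=0$, and it does not change $\theta$. If $E$ lies in its kernel, then $\theta_E=0$. So $\omega_E=0$ by~\eqref{inner}, and hence $E=0$. Lemma~\ref{abelian}, with $L=1$, now gives
$$
\log_p|\Cal C_0|\le\dim\Hom_\Gamma(B,M)+h^1(\Gamma,X)\le b+h^1(\Gamma,X).
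$$
Together with~\eqref{maint}, this proves~\eqref{step}.
\end{proof}

\section{Induction with divisible coefficients}\label{div}

In this section the module $M$ is fixed, and constants may depend on it. Lift the matrices by which the free generators of $\Gamma$ act on $M$ to $\GL_\delta(\mZ_p)$. This makes
$$
Z=(\mQ_p/\mZ_p)^\delta
$$
into a $\Gamma$-module with $\{z\in Z:pz=0\}=M$. We use the notation of Section~\ref{chief} for this $Z$. Since $Z/pZ=0$, the first factor in Lemma~\ref{abelian} disappears. In particular, by~\eqref{maint}, a chief factor $N/N'$ of order $p^b$ satisfies
\begin{equation}\label{omega}
\iota(N,N')\le(d-1)b\delta+\dim\{\omega_E:E\in\Cal C(N,N')\}.
\end{equation}

Call a normal subgroup $K$ of $\Gamma$ \emph{admissible} if it acts trivially on $Z$ and $\Gamma/K$ is $p$-analytic. The kernel of the action on $Z$ is an example. If $K$ is admissible, then $r(K,Y)$ is finite for every finite $\mF_p[\Gamma/K]$-module $Y$, by~\eqref{five} and Lemma~\ref{analytic}.

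\begin{prop}\label{induct}
Let $K$ be admissible. There is a constant $c_K$ such that
$$
\iota(K,N)\le(d-1)\delta\,v_p(|K:N|)+c_K
$$
for every normal subgroup $N$ of $\Gamma$ that is open in $K$.
\end{prop}

\begin{proof}
Let $Y$ be the direct sum of the modules $\Hom(B,M)$, where $B$ runs through the finitely many irreducible $\mF_p[\Gamma/K]$-modules. We show by induction on $|K:N|$ that
\begin{equation}\label{hyp}
\iota(K,N)\le(d-1)\delta\,v_p(|K:N|)+r(K/N,Y).
\end{equation}
Then $c_K=r(K,Y)$ will do. The case $N=K$ is trivial, so let $G=K/N\ne 1$.

\smallskip
\emph{Step 1: removing a minimal normal subgroup.}
Let $B=N_*/N$ be a minimal non-trivial $\Gamma$-invariant subgroup of $G$. If $B$ is not a $p$-group, then~\eqref{hyp} follows from Lemma~\ref{nonp} and the inductive hypothesis for $N_*$.

Suppose that $B$ is a central $p$-subgroup of $G$, and let $X=\Hom(B,M)$. For $E\in\Cal C(N_*,N)$, the map $\theta_E$ gives an element of $\Hom_\Gamma(G,X)$. By~\eqref{inner}, its restriction to $B$ determines $\omega_E$. Since $X$ is a summand of $Y$, the last term of~\eqref{omega} is at most $r(K/N,Y)-r(K/N_*,Y)$. Again~\eqref{hyp} follows.

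We may therefore assume that every such $B$ is a non-central $p$-subgroup. By Clifford's theorem, an irreducible $\mF_p[\Gamma/N]$-module $A$ is semisimple over $G$, and its irreducible $G$-constituents form one $\Gamma$-orbit. Define the \emph{type} of $A$ to be the set of isomorphism classes of these constituents and their duals. Two types are equal or disjoint.

For a type $\tau$, let $C_\tau$ be the group of elements of $G$ acting trivially on all members of $\tau$. Thus $C_\tau=C_G(A)$ for every $A$ of type $\tau$. Let $D_\tau$ be the intersection of the kernels of all $G$-equivariant homomorphisms from $C_\tau$ to members of $\tau$. Both groups are $\Gamma$-invariant. The section $C_\tau/D_\tau$ is an elementary abelian $p$-group, and all its $\Gamma$-chief factors have type $\tau$. (It is a variant of a crown in the sense of Gasch\"utz.)

Let $B=N_*/N$ have type $\tau$. As $G$ acts trivially on $M$, the $G$-module $X=\Hom(B,M)$ is a direct sum of members of $\tau$. So $\theta_E$ vanishes on $D_\tau$ for every $E\in\Cal C(N_*,N)$. If $B\le D_\tau$, then each $\omega_E$ is zero by~\eqref{inner}, and~\eqref{hyp} follows from~\eqref{omega}. Hence we may assume that no $B$ is contained in the corresponding $D_\tau$.

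\smallskip
\emph{Step 2: finding a direct factor.}
Let $\tau_1,\ldots,\tau_k$ be the distinct types of the minimal $\Gamma$-invariant subgroups of $G$. By the last assumption, $\bigcap_jD_{\tau_j}=1$. Number the types so that $|C_{\tau_1}|$ is least, write $\tau=\tau_1$, and put
$$
W=C_\tau\cap D_{\tau_2}\cap\cdots\cap D_{\tau_k}.
$$
Then $W\cap D_\tau=1$.

No $\Gamma$-chief factor $A_1/A_2$ of $G$ with $A_2\ge C_{\tau_j}$ has type $\tau$. Indeed, if it did, then $C_\tau=C_G(A_1/A_2)\ge A_1>C_{\tau_j}$, contrary to the choice of $\tau$. For $j\ge 2$, no chief factor within $C_{\tau_j}/D_{\tau_j}$ has type $\tau$ either. Now $G/W$ is a subdirect product of $G/C_\tau$ and the groups $G/D_{\tau_j}$ with $j\ge 2$. So $G/W$ has no $\Gamma$-chief factor of type $\tau$. It follows that $C_\tau/WD_\tau$ is trivial, whence
$$
C_\tau=W\times D_\tau.
$$
All $\Gamma$-chief factors within $W$ have type $\tau$. Also $W\ne 1$, since a minimal invariant subgroup of type $\tau$ lies in $C_\tau$ but not in $D_\tau$.

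Write $W=N_0/N$. By the inductive hypothesis for $N_0$, it remains to prove that
\begin{equation}\label{goal}
\iota(N_0,N)\le(d-1)\delta\dim W.
\end{equation}

Let $A$ be an irreducible module of type $\tau$, so that $A^K=0$. Let $\psi\in\Hom_\Gamma(C_\Gamma(A)/N_0,A)$. The induced map $C_\tau\to A$ vanishes on $W$ and on $D_\tau$, so $\psi$ vanishes on $K\cap C_\Gamma(A)$. This group contains $[K,C_\Gamma(A)]$. Hence $\psi$ takes values in $A^K$, and $\psi=0$. By~\eqref{five} and Theorem~\ref{cfsg}(i),
\begin{equation}\label{half}
h^1(\Gamma/N_0,A)=h^1(\Gamma/C_\Gamma(A),A)\le\tfrac12\dim A.
\end{equation}

Choose a normal subgroup $L$ of $\Gamma$ with $N\le L\le N_0$ that is minimal subject to the condition
\begin{equation}\label{defL}
h^1(\Gamma/L,A)=h^1(\Gamma/N_0,A)\quad\text{for all irreducible $A$ of type $\tau$.}
\end{equation}
Refine $N_0\ge L\ge N$ to a chief series of $\Gamma$. Let $B=N_1/N_2$ be a factor of this series, of order $p^b$, and let $X=\Hom(B,M)$. Every composition factor of $X$ has type $\tau$. We shall show that $\log_p|\Cal C(N_1,N_2)|\le(d-1)b\delta$, which gives~\eqref{goal}.

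\smallskip
\emph{Step 3: factors above $L$.}
Suppose that $N_2\ge L$. Summing~\eqref{half} and~\eqref{defL} over the composition factors of $X$, we obtain
$$
h^1(\Gamma/N_1,X)\le h^1(\Gamma/L,X)\le b\delta/2.
$$
By Lemma~\ref{bilinear}(i), the classes with $\omega_E=0$ form a subgroup of index at most $p^{b\delta/2}$ in $\Cal C(N_1,N_2)$. By~\eqref{inner}, they satisfy $\theta_E(N_1)=0$. Lemma~\ref{abelian} therefore gives
$$
\log_p|\Cal C(N_1,N_2)|\le b\delta/2+b\delta/2\le(d-1)b\delta.
$$

\smallskip
\emph{Step 4: factors below $L$.}
Let $A$ be irreducible of type $\tau$. We claim that the restriction map $H^1(\Gamma/N,A)\to\Hom_\Gamma(L/N,A)$ is surjective. Let $\psi$ be a non-zero element of the target, with kernel $L'/N$. Then $L/L'\cong A$. By the minimality of $L$, there are an irreducible module $A'$ of type $\tau$ and a class in $H^1(\Gamma/L',A')$ that is not inflated from $\Gamma/L$. This class restricts to a non-zero equivariant map $\psi':L/L'\to A'$, which must be an isomorphism. Applying $\psi\circ(\psi')^{-1}$ to the coefficients, we obtain a class that restricts to $\psi$. This proves the claim. By~\eqref{five} and~\eqref{euler},
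$$
r(L/N,A)+h^1(\Gamma/L,A)=h^1(\Gamma/N,A)\le h^1(\Gamma,A)=(d-1)\dim A.
$$
Both terms on the left are subadditive in short exact sequences of modules. Hence
\begin{equation}\label{below}
r(L/N,X)+h^1(\Gamma/L,X)\le(d-1)b\delta.
\end{equation}

Now suppose that $N_1\le L$. The group $L$ acts trivially on $B$ and $Z$, so $E\mapsto\theta_E|_L$ is a homomorphism from $\Cal C(N_1,N_2)$ to $\Hom_\Gamma(L/N,X)$. By~\eqref{inner}, the classes in its kernel have $\omega_E=0$. By Lemma~\ref{abelian}, there are at most $|H^1(\Gamma/L,X)|$ of them. The required bound now follows from~\eqref{below}.
\end{proof}

\begin{cor}\label{small}
For each $\eps>0$ there is a constant $c=c(M,\eps)$ such that
$$
r(N,M)\le(d-1+\eps)\delta\,v_p(|\Gamma:N|)+c
$$
for every open normal subgroup $N$ of $\Gamma$ acting trivially on $M$.
\end{cor}

\begin{proof}
Let $K_0$ be the kernel of the action of $\Gamma$ on $Z$. Given an admissible $K_i$, let $H_i=\Hom_\Gamma(K_i,Z)$, and let $K_{i+1}$ be the intersection of the kernels of the elements of $H_i$. The group $H_i$ is $p$-primary, and its elements of order dividing $p$ form a space of finite dimension $r(K_i,M)$. So $\Hom(H_i,Z)$ is a finitely generated $\mZ_p$-module. Since $K_i/K_{i+1}$ embeds in it, $K_{i+1}$ is admissible.

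Fix an integer $j\ge 1/\eps$, and let $n=v_p(|\Gamma:N|)$. The sections $K_iN/K_{i+1}N$ are abelian $p$-groups, and for some $i<j$ this section has order at most $p^{\eps n}$. Put $K=K_i$ and $N'=K\cap N$. Every element of $\Hom_\Gamma(K/N',Z)$ factors through $K/K_{i+1}N'\cong K_iN/K_{i+1}N$. Hence $\log_p|\Hom_\Gamma(K/N',Z)|\le\eps\delta n$, and Proposition~\ref{induct} gives
$$
\log_p|\Cal C(K,N')|\le(d-1+\eps)\delta n+c_K.
$$
Every finite subgroup of the image of $H_i$ in $\Hom_\Gamma(N',Z)$ is generated by $r(K,M)$ elements. Therefore
$$
r(N',M)\le r(K,M)+\log_p|\Cal C(K,N')|.
$$
Finally, $r(N,M)\le r(N',M)+r(N/N',M)$. As $N/N'$ embeds in $\Gamma/K$, the last term is at most $\delta$ times the rank of $\Gamma/K$. The group $K$ is one of $K_0,\ldots,K_{j-1}$, so the constants may be bounded independently of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{coh}]
The group $\Gamma$ has only finitely many irreducible modules over $\mF_p$ of dimension less than $4/\eps^2$. Apply Corollary~\ref{small} to these and Proposition~\ref{large} to the others. We obtain a constant $c=c(d,p,\eps)$ such that
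\begin{equation}\label{sharp}
r(N,M)\le\big((d-1+\eps)\,v_p(|\Gamma:N|)+c\big)\dim M
\end{equation}
for all open normal $N$ and all irreducible $\mF_p[\Gamma/N]$-modules $M$. Since $h^2(\Gamma/N,M)\le r(N,M)$, the theorem follows.
\end{proof}

\begin{remark}
Let $G=F/D_k$ with $k\ge 2$. Then $h^2(G,\mF_p)\ge\dim D_k/D_{k+1}$. By Lemma~\ref{witt}, the right-hand side is $(d-1+o(1))\log_p|G|$ as $k\to\infty$. So the coefficient $d-1$ in Theorem~\ref{coh} is best possible.
\end{remark}

\section{Counting chief series}\label{count}

Let $\Gamma$ now be any profinite group generated by $d$ elements. For positive integers $y$ and $m$, let $\eta(y,m)$ be the largest value of $|\Hom_\Gamma(N,M)|$, where $N$ is a normal subgroup of index $y$ and $M$ is an irreducible $\Gamma/N$-module of order $m$. If there is no such pair, put $\eta(y,m)=1$.

\begin{lem}\label{series}
There is a constant $c_0=c_0(d)$ with the following property. Every integer $x\ge 2$ has a factorisation $x=m_1\cdots m_t$, with all $m_i\ge 2$, such that
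$$
\log a_x(\Gamma)\le c_0(\log x)^{3/2}+\sum_{i=1}^t\log\eta(m_1\cdots m_{i-1},m_i).
$$
\end{lem}

\begin{proof}
Put $n=\log x$. Let $N$ be a normal subgroup of index $y\le x$, and let $2\le m\le x$. We count the subgroups $N'$ such that $N/N'$ is a chief factor of $\Gamma$ of order $m$.

Suppose that $m=p^\delta$. Then $N'$ is the kernel of an element of $\Hom_\Gamma(N,M)$ for some irreducible $\Gamma/N$-module $M$ of order $m$. The number of such modules is at most $y\le 2^n$. It is also at most $|\GL_\delta(p)|^d\le 2^{d(\log m)^2}$. The smaller of these two bounds is at most $m^{\sqrt{dn}}$. So there are at most $m^{\sqrt{dn}}\eta(y,m)$ possibilities for $N'$.

If $m$ is not a prime power, then $N/N'\cong T^k$ with $T$ non-abelian and simple. In this case $N'$ is the intersection of $N$ with the kernel of a homomorphism $\Gamma\to\Aut(T^k)$. By Theorem~\ref{cfsg}(iii), there are at most $2\log m\le m$ possibilities for $T^k$, and $|\Aut(T^k)|\le m^2k!\le m^{2+\log n}$. So there are at most $m^{1+d(2+\log n)}$ possibilities for $N'$.

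In both cases the number is at most $m^{O(\sqrt n)}\eta(y,m)$. Every normal subgroup of index $x$ is reached from $\Gamma$ by a chief series, and the orders of its factors form an ordered factorisation of $x$. There are at most $x^2$ ordered factorisations; this follows by induction from $\sum_{m\ge 2}m^{-2}<1$. We choose the one that accounts for the most subgroups and multiply the bounds for its steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eps>0$ and $p_0=2^{1/\eps}$. For $x=\prod p^{n_p}$ we have
\begin{equation}\label{tail}
\sum_pn_p^2\log p\le(\log x)^2\quad\text{and}\quad\sum_{p>p_0}n_p^2\log p\le\eps(\log x)^2.
\end{equation}
A direct product of $d$-generator groups of pairwise coprime orders is generated by $d$ elements. So $f_d(x)\ge\prod_{p\le p_0}f_d(p^{n_p})$. Since $\eps$ is arbitrary, the lower bound follows from Proposition~\ref{lowerb} and~\eqref{tail}.

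For the upper bound, let $\Gamma$ be the profinite completion of $F_d$. Put $\lambda_p=d-1+\eps$ for $p\le p_0$ and $\lambda_p=d+1$ for $p>p_0$. By~\eqref{sharp} and Proposition~\ref{large}, there is a constant $c=c(d,\eps)$ such that
$$
\log\eta(y,p^\delta)\le(\lambda_pv_p(y)+c)\,\delta\log p
$$
for all $y$, $p$ and $\delta$. For any factorisation $x=m_1\cdots m_t$, we have
$$
\sum_iv_p(m_1\cdots m_{i-1})\,v_p(m_i)\le n_p^2/2.
$$
Hence, by Lemma~\ref{series} and~\eqref{tail},
\begin{align*}
\log a_x(F_d)&\le\tfrac12\sum_p\lambda_pn_p^2\log p+c\log x+c_0(\log x)^{3/2}\\
&\le\frac{d-1}2\sum_pn_p^2\log p+2\eps(\log x)^2
\end{align*}
for all large $x$. The theorem follows from~\eqref{fa}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{free}]
For the first assertion, the upper bound follows by summing over all indices up to $x$ and using~\eqref{fa} and~\eqref{tail}. The largest power of $2$ not exceeding $x$ gives the lower bound, both for $s_x(F_d)$ and for the number of $d$-generator groups of order at most $x$.

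Now let $y=\prod p^{n_p}\le x$ have odd part $y'\ge x^\eps$. Then
$$
\sum_pn_p^2\log p\le(\log x)\sum_pn_p\le(\log x)\Big(\log\frac y{y'}+\frac{\log y'}{\log 3}\Big)\le\Big(1-\frac\eps3\Big)(\log x)^2.
$$
By Theorem~\ref{main}, the groups of all such orders $y$ form a proportion tending to~$0$.
\end{proof}

\section{Subgroups of finite index}\label{finind}

By Lemma~\ref{series}, fast normal subgroup growth of a group $\Delta$ forces some $r_\Delta(N,M)$ to be large. For pro-$p$ groups, a connection of this kind is used in~\cite{BS}. To solve Problem~\ref{pindex} we must replace $N$ by a subgroup that is normal in a larger group. Passing to the core of $N$ may lose the homomorphisms to $M$. We use instead a measuring argument of the kind due to A.~Chermak and A.~Delgado~\cite{CD}.

\begin{lem}\label{super}
Let $L_1$ and $L_2$ be open normal subgroups of a finitely generated profinite group $\Delta$. Suppose that both act trivially on a finite $\mF_p\Delta$-module $X$. Then
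$$
r_\Delta(L_1L_2,X)+r_\Delta(L_1\cap L_2,X)\ge r_\Delta(L_1,X)+r_\Delta(L_2,X).
$$
\end{lem}

\begin{proof}
Suppose that $\phi_1\in\Hom_\Delta(L_1,X)$ and $\phi_2\in\Hom_\Delta(L_2,X)$ agree on $L_1\cap L_2$. Then $y_1y_2\mapsto\phi_1(y_1)+\phi_2(y_2)$ is a well-defined equivariant map on $L_1L_2$. It is a homomorphism, because $\phi_1$ is invariant under conjugation by $L_2$. Thus the sequence
$$
\Hom_\Delta(L_1L_2,X)\to\Hom_\Delta(L_1,X)\oplus\Hom_\Delta(L_2,X)\to\Hom_\Delta(L_1\cap L_2,X)
$$
is exact, and the inequality follows.
\end{proof}

\begin{prop}\label{up}
Let $\Delta$ be an open normal subgroup of a finitely generated profinite group $\Gamma$, and let $\alpha>0$. There are positive constants $\alpha'$ and $\kappa$ such that, for all large $n$,
$$
s_{2^n}(\Delta)\ge 2^{\alpha n^2}\quad\text{implies}\quad s_{2^{\kappa n}}(\Gamma)\ge 2^{\alpha'n^2}.
$$
\end{prop}

\begin{proof}
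Let $k=|\Gamma:\Delta|$, and take $d$ so that $\Delta$ is generated by $d$ elements. Suppose that $n$ is large and $s_{2^n}(\Delta)\ge 2^{\alpha n^2}$. Then $\log a_x(\Delta)\ge\alpha n^2-n$ for some $x\le 2^n$. In Lemma~\ref{series}, applied to $\Delta$, at least one of the numbers $\eta(m_1\cdots m_{i-1},m_i)$ must exceed $m_i^{\alpha n/2}$. So there are a normal subgroup $N$ of $\Delta$ and an irreducible $\mF_p[\Delta/N]$-module $M$, of dimension $\delta$ say, such that
$$
|\Delta:N|\le 2^n,\qquad p^\delta\le 2^n,\qquad r_\Delta(N,M)\ge\alpha n\delta/2.
$$
Write $\Delta$ as a quotient of a free profinite group and apply Proposition~\ref{large} to the preimage of $N$. This gives $\alpha n/2\le(d+1)n/\log p+d+19$. Hence $p$ is bounded in terms of $\alpha$ and $d$.

Let $X$ be the $\Gamma$-module induced from $M$. Its restriction to $\Delta$ is a direct sum of $k$ conjugates of $M$. Let $C=C_\Delta(X)$, and let $N^\circ$ be the core of $N$ in $\Gamma$. Both are normal in $\Gamma$, and $N^\circ\le N\cap C$. Moreover,
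$$
|\Delta:N^\circ|\le 2^{kn}\quad\text{and}\quad\log_p|\Delta:C|\le k\min(n,\delta^2)\le k\delta\sqrt n.
$$
If $M^u$ is the largest power of $M$ that is an equivariant quotient of $N/(N\cap C)$, then
$$
r_\Delta(N/(N\cap C),M)=u\dim\End_\Delta(M)\le u\delta\le\log_p|\Delta:C|.
$$
Therefore
$$
r_\Delta(N\cap C,X)\ge r_\Delta(N\cap C,M)\ge\alpha n\delta/2-k\delta\sqrt n\ge\alpha n\delta/3.
$$

Consider the finite lattice of normal subgroups $L$ of $\Delta$ with $N^\circ\le L\le C$. The group $\Gamma$ acts on it by conjugation. Since $X$ is a $\Gamma$-module, this action preserves the function $r_\Delta(L,X)$. By Lemma~\ref{super}, the subgroups at which this function attains its maximum are closed under products. Let $L$ be the largest of them. Then $L$ is normal in $\Gamma$, and $r_\Delta(L,X)\ge\alpha n\delta/3$.

Since $L$ is normal in $\Gamma$, all conjugates of $M$ contribute equally to $r_\Delta(L,X)$. By Frobenius reciprocity,
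$$
r_\Gamma(L,X)=r_\Delta(L,M)=r_\Delta(L,X)/k.
$$
The $\Gamma$-module $X$ has at most $k$ composition factors, each of dimension at most $k\delta$. So one of them, say $A$, of dimension $a$, satisfies
$$
r:=r_\Gamma(L,A)\ge\beta na,\qquad\text{where }\beta=\alpha/(3k^3).
$$

Let $e=\dim\End_\Gamma(A)$, so that $e\le a$. Then $L$ has an equivariant quotient $A^m$, where $m=r/e\ge\beta n$. Put $j=\lceil\beta n/(4a)\rceil$. As $n$ is large, $j\le m/2$. The submodules of $A^m$ with quotient $A^j$ correspond to the subspaces of codimension $j$ in $\mF_{p^e}^m$. Their number is at least
$$
p^{ej(m-j)}\ge p^{jr/2}\ge 2^{\beta^2n^2/8}.
$$
They give distinct normal subgroups of $\Gamma$, each of index
$$
|\Gamma:L|\,p^{ja}\le k\,2^{kn}\,p^{\beta n/4}\,p^{k\delta}\le k\,2^{2kn}\,p^{\beta n/4}.
$$
Since $p$ is bounded, this is at most $2^{\kappa n}$ for a suitable constant $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{index}]
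Passing to profinite completions, we may assume that $\Gamma$ is profinite. Let $k=|\Gamma:\Delta|$, and let $N$ be a normal subgroup of $\Gamma$ of index at most $x$. Then $N\cap\Delta$ is normal in $\Delta$, of index at most $x$. The group $N$ is generated by $N\cap\Delta$ and at most $\log k$ of its cosets in $\Gamma$. Hence $s_x(\Gamma)\le(kx)^{\log k}s_x(\Delta)$. So both type and strict type $x^{\log x}$ pass to open subgroups.

Conversely, suppose that $\Delta$ has either of these properties. By what we have just shown, so does the core of $\Delta$ in $\Gamma$. Proposition~\ref{up}, applied to the core, shows that $\Gamma$ has the same property.
\end{proof}

\end{document}
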